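\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Bun}{\mathrm{Bun}_G}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\Spa}{\mathrm{Spa}\,}
\newcommand{\pD}{{}^pD}
\newcommand{\DU}{D^{\mathrm{ULA}}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
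\newcommand{\hG}{\hat{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ul}{{\underline{\lambda}}}

\title{The Perverse Amplitude of Hecke Operators at Non-Generic Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every connected reductive group $G$ over a $p$-adic field, we bound the failure of perverse t-exactness of Hecke operators on $\Bun$ after localizing at a semisimple L-parameter $\phi$, generic or not.
The operator of highest weight $\lambda$ moves perverse degrees by at most the largest value of $\langle\lambda,h_N\rangle$, where $N$ runs over the monodromy operators compatible with $\phi$ and $h_N$ is the Jacobson-Morozov cocharacter.
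This holds over $\Ql$ for all $\ell$-integral parameters, and over $\Fl$ for all parameters once $\ell$ exceeds a bound depending only on $\lambda$ and the L-group.
No classical or categorical Langlands correspondence is assumed.
As applications we bound the degrees in which a non-generic parameter can occur in the torsion cohomology of local and global Shimura varieties, at arbitrary level, in the direction predicted by Koshikawa and Shin.
The proof combines an Artin vanishing theorem for sheaves pulled back from $\Bun$ with the derived Satake equivalence.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a $p$-adic field $F$, whose residue field has $q$ elements, and a connected reductive group $G$ over $F$.
Our coefficient field $\Lambda$ is $\Ql$ or $\Fl$, with $\ell\neq p$.
Fargues and Scholze \cite{FS} attach to each representation $V$ of $\hG$ a Hecke operator $T_V$ on the category $D(\Bun)$ of $\Lambda$-sheaves on the stack of $G$-bundles on the Fargues-Fontaine curve.
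These operators compute the cohomology of local and global Shimura varieties.
To ask in which degrees that cohomology lives is to ask how far $T_V$ is from being exact for the perverse t-structure.

The answer should depend on the L-parameter.
For a semisimple parameter $\phi$, let $\DU_\phi\subset D(\Bun)$ be the category of ULA sheaves with Fargues-Scholze parameter $\phi$, and let
\[
\cV_\phi=\{N\in\hg\ \text{nilpotent}:\ \Ad\,\phi(w)N=|w|N\ \text{for all }w\in W_F\}
\]
be the variety of monodromy operators compatible with $\phi$.
One calls $\phi$ \textit{generic} if $\cV_\phi=0$.

\begin{conjecture}\label{GenConj}\textup{\cite[Conjecture 2.4.1]{Han}}
If $\Lambda=\Ql$ and $\phi$ is generic, then every $T_V$ is perverse t-exact on $\DU_\phi$.
\end{conjecture}

Hamann and Lee \cite[Conjecture 6.4]{HL} made a similar conjecture with torsion coefficients and proved cases of it, building on the vanishing theorems that began with Caraiani-Scholze \cite{CS}.
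For unramified groups and unramified generic parameters, exactness is proven in \cite[Theorem 12.6.2]{GHILZ}, following Yang-Zhu \cite{YZ}.
Castro \cite{Cas} deduces Conjecture \ref{GenConj} for quasi-split groups from the classical correspondence together with several conjectural properties of the categorical one.

Away from the generic locus exactness fails, and the failure should be measured by Arthur's $\mathrm{SL}_2$.
Koshikawa and Shin \cite{KS} used Arthur's formalism to predict a range of degrees, governed by nilpotent orbits, for the non-generic part of the cohomology of Shimura varieties and their local analogues.
The goal of this paper is to prove such a bound on $\Bun$ itself.

For a nilpotent element $N\in\hg$, let $h_N$ be the dominant cocharacter of $\hG$ given by its weighted Dynkin diagram.
For a dominant weight $\lambda$ of $\hG$, let $V_\lambda$ be the indecomposable tilting module of highest weight $\lambda$, which is irreducible if $\Lambda=\Ql$, and put
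\[
a_\phi(\lambda)=\max_{N\in\cV_\phi}\langle\lambda,h_N\rangle .
\]
A parameter over $\Ql$ is \textit{integral} if its image is relatively compact.
We write $Q$ for the finite quotient through which $W_F$ acts on $\hG$.

\begin{thm}\label{IntroMain}\textup{(Theorem \ref{MainThm})}
Suppose that $\Lambda=\Ql$ and $\phi$ is integral, or that $\Lambda=\Fl$ and $\ell\geq\ell_0$, where $\ell_0$ depends only on $\hG\rtimes Q$ and $\lambda$.
Then on $\DU_\phi$ we have
\[
T_{V_\lambda}(\pD^{\leq0})\subset\pD^{\leq a_\phi(\lambda)},\qquad T_{V_\lambda}(\pD^{\geq0})\subset\pD^{\geq-a_\phi(\lambda)}.
\]
\end{thm}

There is no restriction on $G$, on $p$, or on the ramification of $\phi$.
The case $\cV_\phi=0$ is Conjecture \ref{GenConj} for all integral parameters.
At the other extreme, the constant sheaf is perverse, and $T_{V_\lambda}\Lambda=H^*(\Gr,S_{V_\lambda})\otimes\Lambda$ has perverse cohomology in the degrees $\pm\langle\lambda,h_N\rangle$ with $N$ regular.
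So the bound is attained there.

\begin{rem}
We do not treat non-integral parameters over $\Ql$, because our geometric input is proven with torsion coefficients.
We also do not make $\ell_0$ explicit.
It is independent of $p$, $F$ and $\phi$, so for instance $q\equiv1\pmod\ell$ is allowed.
\end{rem}

\begin{cor}\textup{(Corollaries \ref{LocalCor} and \ref{GlobalCor})}
Under the hypotheses of Theorem \ref{IntroMain}, $\phi$ does not occur in the compactly supported cohomology of a basic local Shimura variety of dimension $d$ and type $\mu$ in degrees above $d+a_\phi(\mu)$.
For a compact Shimura variety of Hodge type, $p>2$ and $\ell\geq\ell_0$, the $\phi$-part of the $\Fl$-cohomology at infinite level at $p$ lies in degrees $[d-a_\phi(\mu),\,d+a_\phi(\mu)]$.
\end{cor}

\begin{example}
Let $G=\mathrm{GL}(n)$ and $\mu=(1,0,\dots,0)$, and let $\phi$ be unramified.
Then $a_\phi(\mu)$ is the largest $k$ such that the multiset of Frobenius eigenvalues contains a chain $\alpha,q\alpha,\dots,q^k\alpha$.
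This is the shape of Boyer's theorem \cite{Boy} for Harris-Taylor Shimura varieties.
\end{example}

The proof lets the whole derived Satake category act on $D(\Bun)$, and has three steps.
First, we show that the $*$-extension of the constant sheaf on a Schubert cell raises perverse degrees by at most the dimension of the underlying flag variety (Theorem \ref{CostThm}).
In algebraic geometry this would follow from Artin vanishing.
For general overconvergent sheaves on affinoids Artin vanishing is false, but we prove it for sheaves with a unique continuation property (Theorem \ref{ArtinThm}), and sheaves pulled back from $\Bun$ have that property.

Second, under derived Satake the Lefschetz operator on the kernel of $T_V$ becomes the tautological element $N\in\hg$ acting on $V$.
We construct Koszul kernels supported on $\{N^{a+1}=0\}$ and bound their costalks (Proposition \ref{KoszulProp}).
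Together with the first step, this shows that $T_V$ has amplitude at most $a$ wherever $N^{a+1}$ acts tensor-nilpotently.
Third, the Lefschetz operator is Weil-equivariant up to a Tate twist.
This forces it to behave like a point of $\cV_\phi$, which gives the required nilpotence (Proposition \ref{NilpProp}).

Several of these ideas have antecedents.
The use of Artin vanishing on Schubert cells was suggested by the proof of F{\ae}rgeman and Raskin \cite{FR} that Hecke functors are exact on the tempered quotient in geometric Langlands.
Applying Artin's theorem to nearby cycles on formal models follows \cite{CS}.
The orbit-by-orbit weight estimate, and its combination with self-duality, are modeled on Achar-Hardesty \cite{AH}.
A Weil-equivariant form of derived Satake appears in Bando \cite{Ban2}; we prove directly the small part of it that we need.

Section 2 collects the background on $\Bun$ and on Hecke kernels.
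Section 3 carries out the three steps and proves the main theorem, and Section 4 gives the applications.
The appendix, which is independent of the rest, proves the Artin vanishing theorem.

\subsection{Notation}

\begin{itemize}
\item $C^\sharp$ is the completed algebraic closure of $F$ and $C$ is its tilt.
We identify $D(\Bun)=D_{\mathrm{lis}}(\Bun,\Lambda)$ with $D_{\mathrm{lis}}(\Bun\times\Spd C,\Lambda)$ \cite[Proposition VII.7.3]{FS}.
We fix $\sqrt q\in\Lambda$, and omit Tate twists unless they matter.
\item For $b\in B(G)$, $i_b$ is the inclusion of the stratum of $\mathcal{E}_b$, and $d_b=\langle2\rho,\nu_b\rangle$.
\item For a dominant cocharacter $\lambda$, $j_\lambda$ is the inclusion of the Schubert cell $\Gr_\lambda$, of dimension $d_\lambda=\langle2\rho,\lambda\rangle$.
It fibers over a flag variety $G/P_\lambda$ of dimension $m_\lambda$.
If $L_\lambda$ is the Levi, then $\dim G=\dim L_\lambda+2m_\lambda$.
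\item For an extension $K'/K$ of nonarchimedean fields, $d(K'/K)$ is the transcendence degree of the residue extension plus the rational rank of $|K'^\times|/|K^\times|$.
It is additive in towers.
For a rank one point $x$ over $C$, with completed residue field $\cH(x)$, we put $d(x)=d(\cH(x)/C)$.
On a diamond we use the algebraically closed residue field instead.
\item For a closed subset $Z\subset U$ we write $H^i(Z,\cF)=H^i(U,\cF\otimes\Lambda_Z)$.
\item ``For large $\ell$'' always means larger than a constant depending only on $\hG\rtimes Q$ and the integers and weights under discussion.
\end{itemize}

\section{Technical foundations}

\subsection{Review of Fargues-Scholze Theory}\label{FSSect}

A complex $A\in D(\Bun)$ is ULA if and only if $(i_b^*A)^K$ is perfect for all $b$ and all open pro-$p$ subgroups $K\subset G_b(F)$ \cite[Theorem V.7.1, Proposition VII.7.9]{FS}.
It lies in $\pD^{\leq0}$ if $i_b^*A\in D^{\leq d_b}$ for all $b$, and in $\pD^{\geq0}$ if $i_b^!A\in D^{\geq d_b}$ for all $b$.
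ULA complexes are preserved by Hecke operators \cite[Theorem IX.2.2]{FS}, and by Verdier duality $\DD$ and perverse truncation \cite[Section 1.2]{Han}.

For an admissible representation $\pi$ of $G_b(F)$ put $A_\pi=i_{b!}\pi[-d_b]$.
If $\pi$ is irreducible then $\End(A_\pi)=\Lambda$, so $A_\pi$ has a semisimple parameter \cite[Proposition IX.4.1]{FS}.
By definition, $\DU_\phi$ consists of the ULA complexes such that $A_\pi$ has parameter $\phi$ for every irreducible subquotient $\pi$ of the cohomology of every stalk.
By Hansen's appendix to \cite{HL}, each ULA complex is the direct sum of components $A_\phi\in\DU_\phi$, there are no maps between different components, and Hecke operators respect the decomposition.
In particular $\DU_\phi$ is stable under perverse truncation.

\begin{lem}\label{Reduction}
Suppose that $T_VA_\pi$ and $T_{V^*}A_\pi$ lie in $\pD^{\leq a}$ for all irreducible $\pi$ such that $A_\pi$ has parameter $\phi$.
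Then on $\DU_\phi$, $T_V$ takes $\pD^{\leq0}$ to $\pD^{\leq a}$ and $\pD^{\geq0}$ to $\pD^{\geq-a}$.
\end{lem}

\begin{proof}
The functors $A\mapsto(i_b^*A)^K$ are corepresented by compact generators, and Hecke operators preserve compact objects \cite[Proposition VII.7.4, Theorem IX.2.2]{FS}.
So $A\mapsto(i_b^*T_VA)^K$ commutes with colimits, depends on finitely many strata, and has finite amplitude.
For the first claim we may therefore take $A=A_\pi$ with $\pi$ admissible.
Such a $\pi$ is the union of its finitely generated subrepresentations, which have finite length \cite[II.5.10]{Vig}.
This proves the first claim, for both $V$ and $V^*$.

Let $A\in\pD^{\geq0}$ and $B={}^p\tau^{<-a}T_VA\in\DU_\phi$.
Then $\Hom(B,T_VA)=\Hom(T_{V^*}B,A)=0$, because $T_{V^*}B\in\pD^{<0}$.
Hence $B=0$.
\end{proof}

\begin{lem}\label{Lattice}
If $\pi$ is irreducible over $\Ql$ and $A_\pi$ has integral parameter, then $\pi$ has an admissible lattice over the ring of integers of a finite extension of $\mathbb{Q}_\ell$.
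\end{lem}

\begin{proof}
By \cite[Theorem IX.7.2, Corollary IX.7.3]{FS}, the parameter of the supercuspidal support $\sigma$ of $\pi$ induces that of $A_\pi$ up to a twist by powers of $\sqrt q$.
So it is integral, and the central character of $\sigma$ is integral \cite[Theorem IX.0.5]{FS}.
Hence $\sigma$ is integral, and so are the subquotients of its parabolic induction \cite[II.4]{Vig}.
\end{proof}

\subsection{Hecke Kernels and Derived Satake}\label{KernelSect}

Let $\cD_\Lambda$ be the category of ULA complexes with bounded support on the local Hecke stack over $\Spd C$.
It is monoidal under convolution, with unit $\delta$, and is generated by the Satake sheaves $S_V$.
The construction of \cite[Section IX.2]{FS} gives a monoidal action $\cK\mapsto T_\cK$ of $\cD_\Lambda$ on $D(\Bun)$, with $T_{S_V}=T_V$.
It preserves ULA objects and is also defined with $\ell$-adic integer coefficients, compatibly with change of coefficients.
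With torsion coefficients, $T_\cK A=Rh_{2*}(h_1^*A\otimes\cK)$ for the two projections $h_1,h_2$ from the Hecke stack.

Put $\Delta_\lambda=j_{\lambda!}\Lambda[d_\lambda]$ and $\nabla_\lambda=Rj_{\lambda*}\Lambda[d_\lambda]$.
Write $\mathrm{top}(P)$ for the highest degree in which a complex $P$ has cohomology.

\begin{defn}
For $\cK\in\cD_\Lambda$, let $t(\cK)=\max_\lambda\big(\mathrm{top}(j_\lambda^!\cK)+d_\lambda+m_\lambda\big)$.
\end{defn}

Equivariant local systems on $\Gr_\lambda$ are constant.
Filtering by the objects $Rj_{\lambda*}j_\lambda^!\cK$, we see that
\begin{equation}\label{Filt}
\cK\ \text{is a finite iterated extension of objects}\ \nabla_\lambda[m_\lambda+j]\ \text{with}\ j\geq-t(\cK).
\end{equation}

We use two known equivalences.

\begin{thm}\label{Satake}
i) With coefficients in a finite extension of $\mathbb{Q}_\ell$ or its ring of integers, $\cD$ is monoidally equivalent to the equivariant constructible derived category of the complex affine Grassmannian.
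The equivalence respects the Schubert cells and is symmetric monoidal on Satake categories.

ii) With complex coefficients, the latter category is monoidally equivalent to the category of $\hG$-equivariant perfect modules over $\mathrm{Sym}(\hg[-2])$, with $S_W$ corresponding to the free module on $W$.
\end{thm}

Part i) is the composite of \cite[Corollary VI.6.7]{FS}, Bando's comparison of mixed and equal characteristic \cite[Theorems 1.1, 1.5, 1.6]{Ban1}, and the usual specialization from characteristic zero \cite[Section 6.1]{BBD}.
Part ii) is due to Bezrukavnikov and Finkelberg \cite[Theorem 5]{BF}.
We fix $\mathbb{C}\cong\Ql$.

Identify $\hg$ with its dual by a $\hG\rtimes Q$-invariant form.
Let $\cO$ be the ring of functions of $N\in\hg$, with linear functions in degree $2$, and let $\cO_m$ be its part of polynomial degree $m$.
A \textit{free complex} is a bounded complex of graded equivariant $\cO$-modules of the form $W\otimes\cO$.
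A term in cohomological degree $i$ with generators in degree $k$ has \textit{position} $j=i+k$.
By ii), a free complex $\mathcal{P}$ defines an object of $\cD_{\Ql}$ which is an iterated extension of the corresponding sheaves $S_W[-j]$.
This construction is monoidal, and $\Hom(\delta,\mathcal{P}[i])$ is the part of total degree $i$ in $H^*(\mathcal{P})^{\hG}$.

The linear functions give a map $\eta:S_{\hg^*}\to\delta[2]$, whose convolution square vanishes on $\bigwedge^2\hg^*$.
An equivariant map $\beta:U\to\cO_m$ gives a map $[\beta]:S_U\to\delta[2m]$, by lifting to symmetric tensors and applying $\eta^{*m}$.
This is compatible with products.

\begin{rem}\label{Spread}
We pass to $\Fl$ by spreading out.
On the complex Grassmannian, Hom groups with coefficients in a noetherian ring are finitely generated and commute with flat extension of scalars.
So any finite collection of iterated cones on the $S_W$, of maps between them, and of identities between these maps is defined over a finitely generated subring $R\subset\mathbb{C}$.
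After localizing $R$, the finitely many costalks and Hom groups involved are free.
For large $\ell$ there is a map $R\to\overline{\mathbb{Z}}_\ell$, and Theorem \ref{Satake}(i) transports the collection to $\cD_{\overline{\mathbb{Z}}_\ell}$ and $\cD_{\Fl}$, with the same bounds on costalks.
The exceptional primes do not depend on $F$.
In particular $\eta$ and the maps $[\beta]$, in any bounded degree, exist over $\Fl$ for large $\ell$.
\end{rem}

The Weil group acts on $\Spd C$, hence on $\cD_\Lambda$, and $S_V$ is equivariant for $V\in\mathrm{Rep}(\hG\rtimes Q)$.
Call an automorphism of $\hg_{\mathrm{der}}$, or of its dual, a \textit{scaling} if it is a scalar on each simple factor.

\begin{lem}\label{Weil}
Let $\Lambda=\Ql$, or let $\ell$ be large.
For some scaling $s$, the map $\eta\circ s:S_{\hg_{\mathrm{der}}^*}(-1)\to\delta[2]$ is $W_F$-equivariant.
\end{lem}

\begin{proof}
First let $\Lambda=\Ql$.
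On the neutral component of the Hecke stack of $G_{\mathrm{ad}}$, a class in $H^2(-,\Lambda(1))$ is specified by its degrees on the Schubert curves, one for each simple factor.
The Weil group permutes the classes of these curves.
So the class $c$ with all degrees equal to one is invariant, and the map $c:S_{\hg}\to S_{\hg}[2](1)$ is equivariant.

Under Theorem \ref{Satake}(ii), cup product with $c$ is the tautological endomorphism $\mathrm{ad}(N)$ of $\hg\otimes\cO$, up to a scaling.
This is the equivariant form of Ginzburg's theorem that $c$ acts on global cohomology by a principal nilpotent \cite{Gin}, \cite{BF}.
So, by adjunction, $c$ is the composite of the transpose of $\eta\circ s$ with the map induced by $\mathrm{ad}:\hg_{\mathrm{der}}\to\End(\hg)$.
The latter is an equivariant split injection, and the claim follows.

For large $\ell$, the component of $\eta$ on each simple factor generates a free rank one Hom group over $\overline{\mathbb{Z}}_\ell$.
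The Weil group permutes these lattices, so the valuations of the scalars in $s$ are constant along its orbits.
We may thus take them to be units, and reduce to $\Fl$.
\end{proof}

\section{Main Theorem}

\subsection{Costandard Kernels}

\begin{thm}\label{CostThm}
Let $\pi$ be an admissible representation of $G_{b'}(F)$ over a field of characteristic $\ell$, or a representation over $\Ql$ with an admissible lattice as in Lemma \ref{Lattice}.
Then $T_{\nabla_\lambda}A_\pi\in\pD^{\leq m_\lambda}$ for all $\lambda$.
Consequently $T_\cK A_\pi\in\pD^{\leq t(\cK)}$ for every kernel $\cK$.
\end{thm}

The second claim follows from the first by \eqref{Filt}.
For a lattice $\pi^+$, the invariants $(i_b^*T_{\nabla_\lambda}A_{\pi^+})^K$ are perfect complexes, so by Nakayama's lemma it is enough to bound their reductions.
For the rest of this subsection $\Lambda$ is therefore a field of characteristic $\ell$.

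We cover Schubert cells by polydiscs.
Let $\BB$ be the Banach-Colmez space of $\cO(1)$ over $C$.
It is the diamond of the open unit disc over $C$, and evaluation at the point $\infty$ given by $C^\sharp$ is an $F$-torsor $\BB\to\Aff^1_{C^\sharp}$ \cite[Propositions II.2.2, II.2.3]{FS}.
Evaluation lifts to an additive map $x\mapsto\tilde x$ from $\BB$ to $B_{\mathrm{dR}}^+$.
Let $\xi$ be a uniformizer of $B_{\mathrm{dR}}^+(C^\sharp)$.

The preimage $\Omega_\lambda\subset\Gr_\lambda$ of the big cell of $G/P_\lambda$ is the orbit of $\xi^\lambda$ under the positive loop group of the unipotent radical of a Borel.
Order the pairs $(\alpha,i)$ with $\alpha>0$ and $0\leq i<\langle\alpha,\lambda\rangle$ by the height of $\alpha$ and then by $i$.
The formula
\[
(x_{\alpha,i})\mapsto\prod u_\alpha(\tilde x_{\alpha,i}\xi^i)\cdot\xi^\lambda
\]
defines a map $\BB^{d_\lambda}\to\Omega_\lambda$ together with a lift to the loop group.
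This map is an iterated $F$-torsor.
Indeed, the ordering gives a chain of subgroups ending in the stabilizer of $\xi^\lambda$, each normal in the previous one with quotient $\mathbb{G}_a$, and each step is a pullback of $\BB\to\Aff^1_{C^\sharp}$.

For a sequence $\ul=(\lambda_1,\dots,\lambda_k)$, let $\Gr_\ul$ be the space of chains of modifications of types $\lambda_i$ starting from the trivial bundle.
It has dimension $d_\ul=\sum d_{\lambda_i}$, and maps to $\Bun$ by the last bundle.
Multiplying $G(\overline F)$-translates of the above lifts gives maps $X=\BB^{d_\ul}\to\Gr_\ul$, which we call \textit{charts}.
They cover $\Gr_\ul$, and we regard $X$ as a rigid polydisc over $C$.
Call a map a \textit{tower} if it is a finite composite of separated \'etale maps and torsors under pro-$p$ groups.
Since $F/\cO_F$ is discrete, charts are towers.

\begin{lem}\label{ChartLem}
Let $X$ be a chart and let $A$ be a locally bounded ULA complex on $\Bun$.

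i) If $U$ is an affinoid \'etale over $X$, then $H^i(U,A)=0$ if and only if $H_c^{2d_\ul-i}(U,\DD A)=0$.

ii) The pullback of $A$ to $X$ has unique continuation, in the sense of Definition \ref{UCDef}.
\end{lem}

\begin{proof}
Embed $G$ in $\mathrm{GL}(n)$, and let $Z$ be the closed ball over $C^\sharp$ of matrices congruent to $1$ modulo a uniformizer of $F$.
The open pro-$p$ group $K=G(F)\cap Z$ acts freely on $Z$.
The locally spatial diamond $Y=(\Gr_\ul\times Z)/K$ is cohomologically smooth over $\Bun\times\Spd C$, since the Hecke correspondence of a Schubert cell is smooth on both sides.
So $A$ is ULA on $Y$.
The map $X\times Z\to Y$ is a tower, and the dualizing complex $\omega$ of $Y$ pulls back to $\Lambda[2d_\ul+2n^2]$ \cite[Section 24]{Sch}.

Let $C'/C$ and $\rho$ be as in Definition \ref{UCDef}.
Let $D_r\subset\Aff^m_{C'}$ be the closed polydisc of radius $r$, let $j:W=\bigcup_{r<\rho}D_r\to\Aff^m_{C'}$, and let $\overline W$ be the closure of $W$.
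For $Y'$ in a tower over $Y$, consider the following statements, in which $U$ is spatial.
\begin{itemize}
\item[(a)] If $U\to Y'$ is separated \'etale, then $H^i(U,A)=0$ if and only if $H^{-i}_c(U,\DD A\otimes\omega)=0$.
\item[(b)] If $U\to Y'_{C'}\times\Aff^m$ is separated \'etale, then $H^i(U_{\overline W},A)\to\prod_{r<\rho}H^i(U_{D_r},A)$ is injective.
\end{itemize}

For $Y'=Y$, (a) is Verdier duality.
For (b), we first note that $Rj_*\Lambda=\Lambda_{\overline W}$.
When $m=1$ this is standard: the boundary point has cofinal \'etale neighborhoods whose part over $W$ is an annulus, and Kummer covers kill its $H^1$.
The general case follows by smooth base change, because on the open set where $|t_i|$ is the largest coordinate and is bounded below, $W$ is the preimage of a disc under $t_i$.
As $A$ is ULA, for any complex $\mathcal{G}$ on $\Aff^m$ we have
\[
A\boxtimes\mathcal{G}=R\mathcal{H}om\big(\mathrm{pr}_1^*(\DD A\otimes\omega),\,\mathrm{pr}_2^!\mathcal{G}\big)
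\]
by \cite[Proposition IV.2.19, Corollary IV.2.25]{FS}.
So $A\boxtimes-$ commutes with $Rj_*$, and $R\Gamma(U_{\overline W},A)=R\lim_rR\Gamma(U_{D_r},A)$.
The groups $H^i(U_{D_r},A)$ are finite dimensional, again by the ULA property.
Thus there is no $\lim^1$ term, and (b) holds.

Both statements pass trivially along separated \'etale maps.
They also pass along a torsor under a pro-$p$ group.
Indeed, $U$ then descends to a finite level \cite[Proposition 11.23]{Sch}.
Each group in (a) and (b) is the colimit of the corresponding groups at finite levels \cite[Proposition 14.9]{Sch}, and the transition maps are injective because $\ell\neq p$.
So (a) and (b) hold for $X\times Z$.
Since $R\Gamma(Z,\Lambda)=\Lambda$ and $R\Gamma_c(Z,\Lambda)=\Lambda[-2n^2]$, we obtain i), and also (b) for $X$.

For ii), let $f:U\to\Aff^m$ be a map from an affinoid \'etale over $X_{C'}$.
Fix $\epsilon<\rho$ and put $U'=\{(u,t):|f_i(u)-t_i|\leq\epsilon\}\subset U\times\Aff^m$.
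Then $U'_{\overline W}$ projects to $U(f<\rho)$, with section $t=f$, and $U'_{D_r}$ projects to $U(f\leq r)$ for $r\geq\epsilon$.
Now apply (b) to $U'$.
\end{proof}

\begin{lem}\label{DimLem}
i) A rank one point $x$ of a chart $X\to\Gr_\ul$ lying over $b\in B(G)$ satisfies $d(x)\leq d_\ul-d_b$.

ii) For each $b$ there are a cocharacter $\mu$, a chart $S\to\Gr_\mu$ and a rank one point $y\in S$ over $b$ with $\mathrm{cd}_\ell\,\cH(y)\geq d_\mu-d_b$.
\end{lem}

\begin{proof}
Let $R$ be the space of chains of type $\ul$ from the trivial bundle to $\mathcal{E}_b$, with both ends trivialized.
Reading chains backwards makes $R$ a $G(F)$-torsor over an open subset of the space $\Gr'$ of chains starting from $\mathcal{E}_b$.
The space $\Gr'$ is also covered by charts of dimension $d_\ul$.
Towers preserve the function $d$, so $d\leq d_\ul$ on $R$.

The nonempty geometric fibers of $R\to\Gr_\ul$ are copies of $\mathrm{Aut}(\mathcal{E}_b)$.
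Its neutral component is a successive extension of Banach-Colmez spaces of bundles with positive slopes and total degree $d_b$ \cite[Proposition III.5.1]{FS}.
For such a bundle $\mathcal{E}$, choose a trivial subsheaf $\cO^r$ of full rank.
This presents its Banach-Colmez space as an $F^r$-torsor over a successive extension of $\deg\mathcal{E}$ affine lines.
So the maximum of the relative value of $d$ on each nonempty fiber is exactly $d_b$, and additivity of $d$ gives i).

For ii), choose $\ul=(\mu)$ with $R\neq\emptyset$, which is possible by \cite[Proposition III.3.1]{FS}.
In a chart of $\Gr'$, let $z$ be the Gauss point of a small polydisc contained in the open subset above.
Then $\mathrm{cd}_\ell\,\cH(z)=d_\mu$.
We can lift $z$ to $R$, and then lift its image in $\Gr_\mu$ to a chart $S$, over the completion $K$ of an algebraic extension of $\cH(z)$ whose degree is an integer times a power of $p^\infty$.
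This is because compact subgroups of $G(F)$ and of $F$ are virtually pro-$p$.
So $\mathrm{cd}_\ell K=d_\mu$.
Let $y\in S$ be the resulting point.
Then $d(K/\cH(y))\leq d_b$ by the previous paragraph, and ramification theory gives $\mathrm{cd}_\ell K\leq\mathrm{cd}_\ell\,\cH(y)+d(K/\cH(y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CostThm}]
Write $A=A_\pi$ and $m=m_\lambda$.
Fix $b$, take $S$ and $y$ as in Lemma \ref{DimLem}(ii), and let $U$ be any affinoid \'etale over $S$.
The bundle on $S$ is trivialized at $\infty$, so its modifications of type $\lambda$ are parametrized by $S\times\Gr_\lambda$.
(Replacing $\lambda$ by $-w_0\lambda$ changes neither $d_\lambda$ nor $m_\lambda$, so the direction of modification is immaterial.)
Put $e=d_\mu+d_\lambda$.

On a chart $X=S\times\BB^{d_\lambda}$, the complex $A[d_{b'}]$ is an overconvergent sheaf with unique continuation.
By Lemma \ref{DimLem}(i), its stalk at a rank one point $x$ vanishes unless $d(x)\leq e-d_{b'}$.
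Theorem \ref{ArtinThm} gives $R\Gamma(U',A)\in D^{\leq e}$ for every affinoid $U'$ \'etale over $X$.
By Lemma \ref{ChartLem}(i),
\begin{equation}\label{CompBound}
R\Gamma_c(U',\DD A)\in D^{\geq e}.
\end{equation}

The variety $G/P_\lambda$ is covered by $m+1$ general translates of the big cell.
Let $\Omega$ be an intersection of some of the corresponding translates of $\Omega_\lambda$.
Its preimage $\tilde\Omega\subset\BB^{d_\lambda}$ is the nonvanishing locus of a function on the untilt.
So $\tilde\Omega$ is an increasing union of rational subsets of closed polydiscs, and these tilt to affinoids over $C$.
By \eqref{CompBound}, $R\Gamma_c(U\times\tilde\Omega,\DD A)\in D^{\geq e}$.

The compactly supported cohomology of the base of an $F$-torsor is the $F$-coinvariants of that of the total space.
Taking coinvariants is exact, since $F$ is a union of pro-$p$ groups.
Hence $R\Gamma_c(U\times\Omega,\DD A)\in D^{\geq e}$, and Mayer-Vietoris gives $R\Gamma_c(U\times\Gr_\lambda,\DD A)\in D^{\geq e-m}$.
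In other words,
\[
R\Gamma_c(U,T_{\Delta_\lambda}\DD A)\in D^{\geq d_\mu-m}.
\]
Let $A'=T_{\nabla_\lambda}A$.
Since $\Delta_\lambda$ is ULA with dual $\nabla_\lambda$, we have $A'=\DD T_{\Delta_\lambda}\DD A$ \cite[Proposition IV.2.19]{FS}.
Applying Lemma \ref{ChartLem}(i) to $S$ and $A'$, we conclude that $R\Gamma(U,A')\in D^{\leq d_\mu+m}$.

Now let $U$ run through \'etale neighborhoods of $y$.
We find that $R\Gamma(\Gamma,A'_y)\in D^{\leq d_\mu+m}$ for every closed subgroup $\Gamma$ of the absolute Galois group of $\cH(y)$.
That group acts on $A'_y$ through a compact subgroup of $G_b(F)$.
So we can choose $\Gamma$ to be an open subgroup of an $\ell$-Sylow subgroup which maps trivially to $G_b(F)$.
Then $c=\mathrm{cd}_\ell\Gamma\geq d_\mu-d_b$, and $H^c(\Gamma,\Lambda)\neq0$ because $\Gamma$ is pro-$\ell$.
As $R\Gamma(\Gamma,A'_y)=R\Gamma(\Gamma,\Lambda)\otimes A'_y$, it follows that $\mathrm{top}(i_b^*A')\leq d_\mu+m-c\leq d_b+m$.
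\end{proof}

\subsection{Koszul Kernels}

In the next two lemmas we work on the complex Grassmannian with complex coefficients.
For a nilpotent $e\in\hg$, choose an $\mathfrak{sl}_2$-triple containing $e$, with cocharacter $h$.
The \textit{height} of a free complex at $e$ is the largest sum $j+w$, where $W\otimes\cO$ is a term in position $j$ and $w$ is a weight of $h$ on $W$.

\begin{lem}\label{Vanishing}
Let $\mathcal{P}$ be a free complex which is exact outside a closed $\hG$-stable subset $Z$ of the nilpotent cone, and has height at most $t$ at each point of $Z$.
Then $\Hom(\delta,\mathcal{P}[i])=0$ for $i>t-\dim G$.
\end{lem}

\begin{proof}
Filter $\mathcal{P}$ by local cohomology along the orbits in $Z$, and filter each piece by order of pole.
Consider the orbit of $e$.
Let $\mathfrak{n}=\hg/[e,\hg]$ be the normal space, of dimension $c$, and let $\mathfrak{u}$ be the Lie algebra of the unipotent radical of the centralizer of $e$.
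The $\hG$-invariant cohomology of a graded piece is computed by the invariants of the reductive centralizer on
\[
\textstyle\bigwedge^\bullet\mathfrak{u}^*\otimes\mathcal{P}_e\otimes\mathrm{Sym}^k\mathfrak{n}\otimes\det\mathfrak{n}\,[-c].
\]
The internal grading is given by the action of $\mathbb{G}_m$, corrected by $h$ so as to fix $e$.

Let $j_1,\dots,j_c$ be the highest weights of $\mathfrak{sl}_2$ on $\hg$.
The weights on $\mathfrak{n}$ are $-j_i-2$.
So $\mathrm{Sym}^k\mathfrak{n}$ has nonpositive degrees, and $\det\mathfrak{n}[-c]$ has total degree $-\sum(j_i+1)=-\dim G$.
The weights on $\mathfrak{u}^*$ are at most $-1$, so $\bigwedge^\bullet\mathfrak{u}^*$ has total degrees at most $0$.
Finally, $\mathcal{P}_e$ has total degrees at most $t$.
\end{proof}

Let $\DD$ also denote Verdier duality on the Grassmannian, so that $\DD S_W\cong S_W$.

\begin{lem}\label{SelfDual}
If $\cK\neq0$ and $R\Hom(\cK,\cK)$ is bounded above, then
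\[
\mathrm{top}\,R\Hom(\DD\cK,\cK)=2t(\cK)-\dim G.
\]
\end{lem}

\begin{proof}
The complex $R\Hom(\DD\cK,\cK)$ is filtered by the strata, with graded pieces
\[
R_\lambda=R\Hom(j_\lambda^*\DD\cK,j_\lambda^!\cK)=R\Gamma(BL_\lambda,P\otimes P)[-2d_\lambda],\qquad P=j_\lambda^!\cK .
\]
The cohomology of $R_\lambda$ is finitely generated over $H^*(BG)$.
By hypothesis $H^{>0}(BG)$ acts nilpotently on $\cK$, so this cohomology is finite dimensional.
In the spectral sequence
\[
H^*(BL_\lambda,P\otimes P)\otimes H^*(L_\lambda)\Rightarrow H^*(\text{stalk of }P\otimes P)
\]
the top corner survives.
Hence $\mathrm{top}(R_\lambda)+2d_\lambda+\dim L_\lambda$ is not what we want; rather, since the shift $[-2d_\lambda]$ raises degrees,
\[
\mathrm{top}(R_\lambda)=2\,\mathrm{top}(P)-\dim L_\lambda+2d_\lambda=2t_\lambda-\dim G,
\]
where $t_\lambda=\mathrm{top}(P)+d_\lambda+m_\lambda$.
This gives the inequality $\leq$.

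Choose $\lambda$ maximal among those with $t_\lambda=t(\cK)$.
In the open union of the strata $\Gr_\mu$ with $\mu\geq\lambda$, the stratum $\Gr_\lambda$ is closed.
The other strata there contribute only in degrees at most $\mathrm{top}(R_\lambda)-2$, so the top cohomology of $R_\lambda$ survives on this open set.
It lifts to the whole Grassmannian, because no stratum contributes in a higher degree.
\end{proof}

Let $p_1,\dots,p_r$ be homogeneous generators of $\cO^{\hG}$.
Let $\Theta$ be their Koszul complex $\cO\to\cO^r\to\cdots$, with first term in position $0$.
It is supported on the nilpotent cone, each $p_i$ acts on it by zero, and its other terms have negative position.
So $\Theta$ is built from $2^r$ shifts of $\delta$, and
\begin{equation}\label{ThetaCone}
\text{the cone of }\Theta\to\delta\text{ is an iterated extension of objects }\delta[j]\text{ with }j\geq2.
\end{equation}

Fix $V=V_\lambda$ and $a\geq0$, and put $E=\End(V)$.
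For $M\geq1$, the function $N\mapsto(N^{a+1})^{\otimes M}\in E^{\otimes M}$ defines a map
\[
x_M:\delta\to S_{E^{\otimes M}}[2M(a+1)].
\]
It is the transpose of $[\xi_M]$, where $\xi_M:(E^*)^{\otimes M}\to\cO_{M(a+1)}$ is given by the matrix coefficients of this function.
Let $\Phi_M\to\delta$ be the fiber of $x_M$.

\begin{prop}\label{KoszulProp}
Let $\Lambda=\Ql$, or let $\ell$ be large.
There are an integer $k$ and a map $\Xi\to\delta$ in $\cD_\Lambda$ such that $\Phi_M^{*k}\to\delta$ factors through $\Xi$, and $t(S_V*\Xi*\Theta)\leq a$.
\end{prop}

\begin{proof}
By Remark \ref{Spread} we may use complex coefficients.
Let $Z_a\subset\hg$ be the zero locus of the map $x:\hg\to E$, $N\mapsto N^{a+1}$, and let $U$ be its complement.
On $U$ the free complex $\Phi_M$ is a vector bundle placed in cohomological degree $1$.
So for $k>\dim G$ there are no nonzero maps $\Phi_M^{\otimes k}|_U\to\cO_U$ in the equivariant derived category.
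Therefore $\Phi_M^{\otimes k}\to\cO$ lifts to the local cohomology $R\Gamma_{Z_a}\cO$.

Let $\mathfrak{m}$ be the ideal of the origin of $E$.
Local cohomology commutes with base change, so $R\Gamma_{Z_a}\cO$ is the colimit over $n$ of the complexes $Lx^*R\mathcal{H}om(\cO_E/\mathfrak{m}^n,\cO_E)$.
By compactness our map factors through one of them, which we call $\Xi$.
We represent $\Xi$ by a free complex, using the minimal resolution of $\cO_E/\mathfrak{m}^n$.
Its term in cohomological degree $i$ is a sum of modules $W\otimes\cO$, where $W$ is a summand of $E^{\otimes n'}$ for some $n'\geq i$, in position $i-2n'(a+1)$.

Let $Z$ be the set of nilpotent elements of $Z_a$, and let $e\in Z$.
Since $e^{a+1}=0$ on $V$, the weights of $h$ on $V$ lie in $[-a,a]$, and those on $E$ are at most $2a$.
So $\Xi$ has height at most $\max(i-2n')\leq0$ at $e$.
The complex $\cK=V\otimes\Xi\otimes\Theta$ is thus exact outside $Z$, and has height at most $a$ at each point of $Z$.

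The kernel $\DD\cK$ is an iterated extension of the sheaves $S_W[j]$, where $W\otimes\cO$ runs over the terms of $\cK$ and $j$ is the position.
For such a term,
\[
R\Hom(S_W[j],\cK)=R\Hom(\delta,W^*\otimes\cK[-j]).
\]
The weights of $h$ on $W^*$ and on $W$ agree, so $W^*\otimes\cK[-j]$ has height at most $2a$ along $Z$.
Lemma \ref{Vanishing} gives $\mathrm{top}\,R\Hom(\DD\cK,\cK)\leq2a-\dim G$.
The same lemma shows that $R\Hom(\cK,\cK)$ is bounded above.
Hence $t(\cK)\leq a$ by Lemma \ref{SelfDual}.
\end{proof}

\subsection{Nilpotence of the Lefschetz Operator}

Keep $V$ and $a$ as above.
Fix $\tau_1,\dots,\tau_n\in Q$, and let $\hG$ act by conjugation on $P=\prod_i\hG\tau_i\subset(\hG\rtimes Q)^n$.
Choose finitely many integral invariant functions $f_j$ on $P$ which generate $\cO(P)^{\hG}$ in characteristic zero.
Suppose given a point $y\in P(\Lambda)$, scalars $\chi_i\in\Lambda^\times$, a scaling $s$ and a sign $\epsilon$.
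Consider the following equivariant maps $W\to\cO(P)\otimes\cO$, written as functions of $(g,N)\in P\times\hg$:
\begin{enumerate}
\item[(R1)] $u\mapsto\langle\Ad^*(g_i)u-\chi_i^\epsilon u,\ sN_{\mathrm{der}}\rangle$, with $W=\hg_{\mathrm{der}}^*$;
\item[(R2)] $(f_j(g)-f_j(y))^{2^r}$, with $W$ trivial;
\item[(R3)] $p_j(N)$, with $W$ trivial.
\end{enumerate}

\begin{lem}\label{Null}
There are an integer $M$ and finite dimensional submodules $U_1\subset\cO(P)$ and $U_2\subset\cO$, defined over $\mathbb{Z}$, with the following property in characteristic zero and in all large characteristics.
Suppose that the orbit of $y$ is closed, and that $N^{a+1}=0$ on $V$ for every nilpotent $N$ satisfying $\Ad(y_i)N=\chi_iN$ for all $i$.
Then $\xi_M$ is a sum of composites
\[
(E^*)^{\otimes M}\to U_1\otimes W\otimes U_2\to\cO(P)\otimes\cO,
\]
in which the first map is equivariant and the second is multiplication with one of \textup{(R1)--(R3)}.
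\end{lem}

\begin{proof}
First fix the data $(y,\chi,s,\epsilon)$ in characteristic zero, and let $(g,N)$ be a common zero of (R1)--(R3).
Then $N$ is nilpotent, and $e=sN$ is conjugate to $N$.
The element $e$ is an eigenvector of each $g_i$, with eigenvalue $\chi_i^{-\epsilon}$.

Let $L$ be a Levi factor of the Zariski closure of the group generated by the $g_i$, and let $g'$ be the projection of $g$ to $L^n$.
By Richardson \cite{Ric}, $g'$ lies in the unique closed orbit in the closure of the orbit of $g$.
So $g'$ is conjugate to $y$, by (R2).
The unipotent radical acts trivially on the line through $e$, so $\Ad(g_i')e=\chi_i^{-\epsilon}e$.

The reductive group $L$ acts on the affine space of neutral elements of $\mathfrak{sl}_2$-triples containing $e$, and so fixes one.
The third member of that triple is conjugate to $e$, and is an eigenvector of $g'_i$ with eigenvalue $\chi_i^{\epsilon}$.
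For either sign, the hypothesis now gives $N^{a+1}=0$ on $V$.
By the Nullstellensatz, the image of $\xi_M$ lies in the ideal generated by (R1)--(R3) for some $M$.
Complete reducibility gives an equivariant expression, for some $U_1$ and $U_2$.

The hypothesis on $(y,\chi,s,\epsilon)$ is a constructible condition over $\mathbb{Z}$.
For fixed $(M,U_1,U_2)$ so is the conclusion, and these latter constructible sets form a countable directed family.
They cover the former set over every algebraically closed field of characteristic zero.
By compactness of the constructible topology, one of them covers it over $\mathbb{Q}$, and hence over $\mathbb{Z}[1/n_0]$ for some $n_0$.
\end{proof}

\begin{prop}\label{NilpProp}
Let $\Lambda=\Ql$, or let $\ell$ be large.
There is an integer $M$, depending only on $\hG\rtimes Q$, $\lambda$ and $a$, with the following property.
If $\pi$ is irreducible and $A_\pi$ has parameter $\phi$ with $a_\phi(\lambda)\leq a$, then $x_M$ acts by zero on $B=T_\Theta A_\pi$.
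\end{prop}

\begin{proof}
Fix a faithful representation $V_0$ of $\hG\rtimes Q$ over $\mathbb{Z}$.
Choose $\gamma_1,\dots,\gamma_n\in W_F$ such that the triples $(\phi(\gamma_i),\Ad\,\phi(\gamma_i),|\gamma_i|)$ span the same subspace of $\End(V_0)\oplus\End(\hg)\oplus\Lambda$ as those attached to all of $W_F$.
We can take $n$ to be the dimension of this ambient space.
Put $y_i=\phi(\gamma_i)$ and $\chi_i=|\gamma_i|$.

The orbit of $y$ is closed.
Indeed, if $y$ has a limit along a cocharacter, then so does $\phi$, by linearity.
That limit is conjugate to $\phi$ because $\phi$ is semisimple, and the Hilbert-Mumford criterion applies.
Also, by linearity, a nilpotent $N$ with $\Ad(y_i)N=\chi_iN$ for all $i$ lies in $\cV_\phi$.
The weights of its associated cocharacter on $V$ then lie in $[-a,a]$, and $N$ raises them by $2$, so $N^{a+1}=0$ on $V$.
Thus Lemma \ref{Null} applies.
There are only finitely many possibilities for the $\tau_i$, so $M$ can be chosen uniformly.

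Evaluation at the $\gamma_i$ maps the stack of L-parameters to $P/\hG$.
By the spectral action \cite[Theorem X.0.1, Corollary X.1.3]{FS}, each equivariant map $U_1\to\cO(P)$ gives a natural transformation $T_{U_1}\to\mathrm{id}$, compatibly with products.
So an equivariant map $\alpha:U\to U_1\otimes\cO_m\subset\cO(P)\otimes\cO_m$ defines an operator
\[
\alpha_B:\ T_UB\to T_{U_1}T_{\cO_m}B\to T_{U_1}B[2m]\to B[2m],
\]
where the middle arrow comes from $[\mathrm{id}_{\cO_m}]$.
Both constructions are multiplicative.
Hence the operator attached to a homogeneous composite as in Lemma \ref{Null} factors through $T_{U_1}$ applied to a shift of the operator $T_WB\to B[2m']$ attached to the relation.
It remains to see that the relations give zero operators on $B$.

For (R3), this holds because $p_j$ acts by zero on $\Theta$.
For (R2), the excursion operator $f_j-f_j(y)$ kills $A_\pi$, and $B$ is built from $2^r$ shifts of $A_\pi$.
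For (R1), note that under the spectral action $\Ad^*(g_i)$ gives the action of $\gamma_i$ on $T_{\hg^*_{\mathrm{der}}}B$.
So the operator is $\eta_B\circ s\circ(\gamma_i-\chi_i^\epsilon)$.
It vanishes for $s$ as in Lemma \ref{Weil}, and for the sign $\epsilon$ determined by the Tate twist there.
Thus $[\xi_M]$ acts by zero on $B$, and so does its transpose $x_M$.
\end{proof}

\subsection{The Amplitude of Hecke Operators}

\begin{thm}\label{MainThm}
Let $G$ be a connected reductive group over $F$, $\phi$ a semisimple parameter, and $\lambda$ a dominant weight of $\hG$.
Suppose that $\Lambda=\Ql$ and $\phi$ is integral, or that $\Lambda=\Fl$ and $\ell\geq\ell_0(\hG\rtimes Q,\lambda)$.

i) On $\DU_\phi$, the operator $T_{V_\lambda}$ takes $\pD^{\leq0}$ to $\pD^{\leq a_\phi(\lambda)}$ and $\pD^{\geq0}$ to $\pD^{\geq-a_\phi(\lambda)}$.

ii) For parameters such that $\cV_\phi$ is irreducible, $\ell_0$ can be chosen independently of $\lambda$.
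\end{thm}

\begin{proof}
Put $V=V_\lambda$ and $a=a_\phi(\lambda)$.
For a given $\lambda$ only finitely many values of $a$ occur.
For each of them take $M$ from Proposition \ref{NilpProp}, and then $k$ and $\Xi$ from Proposition \ref{KoszulProp}.
Choose $\ell_0$ so that all of these are available.
Since $-w_0h_N=h_N$, we have $a_\phi(-w_0\lambda)=a$.
By Lemma \ref{Reduction} it is therefore enough to show that $T_VA\in\pD^{\leq a}$, for $A=A_\pi$ with $\pi$ irreducible and of parameter $\phi$.

Let $B=T_\Theta A$.
Since $x_M$ acts by zero on $B$, the map $T_{\Phi_M}B\to B$ has a section.
Applying powers of $T_{\Phi_M}$ to this section and composing, we get a section of $T_{\Phi_M}^kB\to B$.
This last map factors through $T_\Xi B$, so $B$ is a retract of $T_\Xi B$.
Hence $T_VB$ is a retract of $T_{S_V*\Xi*\Theta}A$.
By Lemma \ref{Lattice}, Theorem \ref{CostThm} and Proposition \ref{KoszulProp}, we obtain $T_VB\in\pD^{\leq a}$.

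By Theorem \ref{CostThm} again, $T_VA\in\pD^{\leq t}$ for some $t$.
By \eqref{ThetaCone}, the cone of $T_VB\to T_VA$ then lies in $\pD^{\leq t-2}$.
So $T_VA\in\pD^{\leq\max(a,t-2)}$, and iterating proves i).

For ii), choose finitely many generators $\lambda_i$ of the monoid of dominant weights, and an $\ell_0$ which works for all of them.
Let $N_0$ be a general point of $\cV_\phi$.
For large $\ell$, the inequality $\langle\lambda_i,h_N\rangle\leq a$ is equivalent to the closed condition that $N^{a+1}=0$ on $V_{\lambda_i}$.
So $a_\phi(\lambda_i)=\langle\lambda_i,h_{N_0}\rangle$.
If $\lambda=\sum n_i\lambda_i$, then $V_\lambda$ is a summand of $\bigotimes V_{\lambda_i}^{\otimes n_i}$.
The amplitude of $T_{V_\lambda}$ is therefore at most $\sum n_ia_\phi(\lambda_i)=\langle\lambda,h_{N_0}\rangle\leq a_\phi(\lambda)$.
\end{proof}

\section{Applications}

\subsection{Local Shimura Varieties}

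Let $(G,b,\mu)$ be a local Shimura datum with $b$ basic.
Let $\mathcal{M}_K$ be the associated local Shimura variety over $C^\sharp$, of dimension $d=d_\mu$, at an open pro-$p$ level $K\subset G(F)$.

\begin{cor}\label{LocalCor}
Let $\pi$ be an irreducible $G_b(F)$-subquotient of $H^i_c(\mathcal{M}_K,\Lambda)$, with parameter $\phi$.
If the hypotheses of Theorem \ref{MainThm} hold for $\phi$ and $\pm\mu$, then $i\leq d+a_\phi(\mu)$.
\end{cor}

\begin{proof}
By \cite[Section IX.3]{FS}, the complex $R=R\Gamma_c(\mathcal{M}_K,\Lambda)$ is compact, and $R[d]\cong i_b^*T_Vi_{1!}(c\text{-}\mathrm{Ind}_K^{G(F)}\Lambda)$, where $V$ is $V_\mu$ or its dual.
By \cite{DHKM}, its cohomology groups are finitely generated, and their invariants under open pro-$p$ subgroups are finite over the Bernstein center.

Let $\mathfrak{m}$ be the maximal ideal of the center which kills $\pi$, and let $t\geq i$ be the top degree of $R_\mathfrak{m}$.
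By Nakayama's lemma, $H^t(R)/\mathfrak{m}$ has an irreducible quotient $\pi'$.
It has parameter $\phi$, and $\Hom(R,\pi'[-t])\neq0$.
On the other hand,
\[
R\Hom(R[d],\pi')=(i_1^*T_{V^*}i_{b*}\pi')^K .
\]
Since $i_{b*}\pi'\in\DU_\phi\cap\pD^{\geq0}$, this complex lies in degrees at least $-a_\phi(\mu)$.
Hence $d-t\geq-a_\phi(\mu)$.
\end{proof}

\subsection{Global Shimura Varieties}

Let $(\mathbf{G},\mathbf{X})$ be a Shimura datum of dimension $d$, with Hodge cocharacter $\mu$, and let $G=\mathbf{G}_{\mathbb{Q}_p}$.
Let $\mathrm{Sh}_{K^p}$ be the tower of Shimura varieties over $\overline{\mathbb{Q}}$, with a sufficiently small level $K^p$ away from $p$ and infinite level at $p$.
Its cohomology with $\Fl$-coefficients is admissible, so it decomposes according to Fargues-Scholze parameters.
We consider two cases.
\begin{itemize}
\item[(A)] The datum is of Hodge type, the Shimura varieties are compact, and $p>2$.
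Then $R\Gamma(\mathrm{Sh}_{K^p},\Fl)[d]\cong i_1^*T_{V_\mu}\cF$ for a perverse ULA sheaf $\cF$ \cite[Theorem IV and Section 8.6]{DvHKZ}.
\item[(B)] The datum is of PEL type A or C, is unramified at $p$, and satisfies the assumption of \cite{HL} on the codimension of the boundary.
Then $R\Gamma_c(\mathrm{Sh}_{K^p},\Fl)[d]$ has a finite filtration with graded pieces $i_1^*T_{V_\mu}i_{b!}V_b$, where $V_b$ is admissible and lies in degrees at most $d_b$ \cite[Section 3]{HL}.
\end{itemize}

\begin{cor}\label{GlobalCor}
There is a constant $\ell_0$, depending only on $(\mathbf{G},\mathbf{X})$, with the following property.
In cases \textup{(A)} and \textup{(B)}, for all $\ell\geq\ell_0$ with $\ell\neq p$ and all semisimple parameters $\phi$ of $G$ over $\Fl$,
\[
H^i_c(\mathrm{Sh}_{K^p},\Fl)_\phi=0\quad\text{for }i>d+a_\phi(\mu).
\]
In case \textup{(A)} this group also vanishes for $i<d-a_\phi(\mu)$.
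\end{cor}

\begin{proof}
Only finitely many groups $\hG\rtimes Q$ occur as $p$ varies.
Both $T_{V_\mu}$ and $i_1^*$ commute with taking $\phi$-components, and $i_1^*$ is t-exact because the stratum is open.
Now apply Theorem \ref{MainThm} to $\cF_\phi$, respectively to $(i_{b!}V_b)_\phi$.
\end{proof}

The same proof applies to any Shimura variety whose cohomology has a description as in (A) or (B).

\appendix

\section{Artin Vanishing and Unique Continuation}

\subsection{Statement}

In this appendix $C$ is a complete algebraically closed nonarchimedean field of residue characteristic $p$ with a countable dense subset, and $\Lambda$ is a field of characteristic $\ell\neq p$.
Rigid spaces are regarded as adic spaces.

Let $f=(f_1,\dots,f_m)$ be functions on an affinoid $U$.
For $r\in|C^\times|$, let $U(f\leq r)$ be the rational subset where all $|f_i|\leq r$.
For a real number $\rho>0$, let $U(f<\rho)$ be the closed subset where $|f_i|<r$ for all $i$ and all $r\in|C^\times|$ with $r\geq\rho$.

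\begin{defn}\label{UCDef}
A complex $\cF$ on a smooth rigid space $X$ over $C$ has \textit{unique continuation} if the map
\[
H^i(U(f<\rho),\cF)\to\prod_{r<\rho}H^i(U(f\leq r),\cF)
\]
is injective for all $i$, $f$ and $\rho$, and all affinoids $U$ \'etale over $X_{C'}$.
Here $C'$ runs over the complete algebraically closed extensions of $C$ with the same value group.
\end{defn}

\begin{thm}\label{ArtinThm}
Let $\cF$ be an overconvergent \'etale sheaf on $X$ with unique continuation.
Suppose that $\cF_x=0$ at all rank one points with $d(x)>n$.
Then $H^i(U,\cF)=0$ for $i>n$, for every affinoid $U$ \'etale over $X$.
\end{thm}

Some hypothesis beyond overconvergence is needed.
The extension by zero of $\Lambda$ from the open unit disc to the closed one is overconvergent, and has nonzero $H^2$.

\subsection{Proof}

We argue by descending induction over generic fibers.
Let $\cZ_e$ be the class of affinoids
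\[
Z=U\times_V\Spa K,
\]
where $U$ is an affinoid \'etale over $X$, $V$ is an affinoid \'etale over the closed unit polydisc of dimension $e$, and $U\to V$ is any map.
Here $K$ is the completed algebraic closure of $\cH(y)$, for a point $y\in V$ above the Gauss point.
Note that $|K^\times|=|C^\times|$ and that $K$ has a countable dense subset.

Call a function on $Z$ \textit{algebraic} if it comes from $U\times_VV'$ for an \'etale neighborhood $V'$ of $\Spa K\to V$.
Such functions are dense in $\cO(Z)$, so $\cZ_e$ is stable under passing to Weierstrass domains.
Moreover, given $e'$ power-bounded algebraic functions on $Z$, their geometric fiber over the Gauss point of the unit polydisc over $K$ belongs to $\cZ_{e+e'}$.

\begin{lem}\label{FiberUC}
For $Z\in\cZ_e$ and $f\in\cO(Z)^m$, the map $H^i(Z(f<\rho),\cF)\to\prod_{r<\rho}H^i(Z(f\leq r),\cF)$ is injective.
\end{lem}

\begin{proof}
Let $c$ be in the kernel.
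Perturbing $f$ and replacing $V$ by an \'etale neighborhood, we may assume that $f$ comes from $U$.
We may also assume that $c$ comes from a class $c_0$ on $Z_0(f<\rho)$, where $Z_0=U\times_V\Spa L$ and $L$ is the completed maximal unramified extension of $\cH(y)$.
The absolute Galois group of $L$ is pro-$p$, so base change from $L$ to $K$ is injective on cohomology.
Hence $c_0$ vanishes on each $Z_0(f\leq r)$.

Let $D\subset V_K$ be a small closed polydisc around the tautological $K$-point.
It lies over the Gauss point and is connected, so $D\to V$ factors through $\Spa\cH(y)$.
The reduction of $D$ is an affine space, on which every unit is constant.
So the residue field of $\cH(y)$ maps to constants, and Hensel's lemma lifts the map to $D\to\Spa L$.
This lift extends the given map $\Spa K\to\Spa L$ at the center.

We obtain maps $Z\to U'\to Z_0$, where $U'=U\times_VD$ is an affinoid \'etale over $X_K$.
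The pullback of $c_0$ to $U'(f<\rho)$ vanishes on each $U'(f\leq r)$, so it is zero by unique continuation.
Its restriction to $Z(f<\rho)$ is $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ArtinThm}]
We show, by descending induction on $e$, that
\begin{equation}\label{Induct}
H^i(Z,\cF)=0\quad\text{for }Z\in\cZ_e\text{ and }i>n-e.
\end{equation}
The case $e=0$ is the theorem.
Rank one points of $Z$ map to points $x\in X$ with $d(x)\geq e$.
So if $e>n$, then $\cF|_Z=0$ by overconvergence.
Now let $e\leq n$, assume \eqref{Induct} for all larger values of $e$, and suppose that $0\neq c\in H^i(Z,\cF)$ with $i>n-e$.
In particular $i>0$.

\medskip
\noindent\textit{Step 1. If $f$ is a power-bounded algebraic function on $Z$, then $c$ is nonzero on $Z(f-a\leq r)$ for some $a\in\cO_K$ and some $r<1$.}

Extend $f$ to a closed immersion $(f_1,\dots,f_m)$ of $Z$ into the unit polydisc, with algebraic coordinates and $f_1=f$.
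Let $\tilde K$ be the residue field of $K$, and let $\Psi$ be the derived pushforward of $\cF$ along the specialization map from $Z$ to $\Aff^m_{\tilde K}$.
Then $R\Gamma(Z,\cF)=R\Gamma(\Aff^m_{\tilde K},\Psi)$.
By \cite[Section 3.5]{Hub}, the stalk of $\Psi$ at the reduction of $a\in\cO_K^m$ is $R\Gamma(Z((f_j-a_j)_j<1),\cF)$.

Let $\zeta\in\Aff^m_{\tilde K}$ be a point whose closure has dimension $e'\geq1$.
Choose $e'$ of the coordinates which are algebraically independent at $\zeta$, and let $Z'\in\cZ_{e+e'}$ be their geometric fiber over the Gauss point.
The stalk of $\Psi$ at $\zeta$ is a stalk at a closed point for the fiber over the maximal unramified extension of the Gauss point.
Passing from that field to its algebraic closure is a pro-$p$ extension, up to inseparability.
So $H^j(\Psi_\zeta)$ injects into $H^j(Z'(g<1),\cF)$, where $g$ is a translate of the remaining coordinates.
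By Lemma \ref{FiberUC} and the inductive hypothesis, this group vanishes for $j>n-e-e'$.

Thus the sheaf $\mathcal{H}^j\Psi$ has nonzero stalks only at points of dimension at most $\max(0,n-e-j)$.
By Artin's theorem \cite[XIV.3.1]{SGA4}, its cohomology on $\Aff^m_{\tilde K}$ vanishes above that degree.
Since $i>n-e$, the group $H^i(Z,\cF)$ therefore injects into $H^0(\Aff^m_{\tilde K},\mathcal{H}^i\Psi)$.
So $c$ has a nonzero stalk at some closed point.
By Lemma \ref{FiberUC} it is nonzero on $Z((f_j-a_j)_j\leq r)$ for some $r<1$, and hence on the larger set $Z(f-a_1\leq r)$.

\medskip
\noindent\textit{Step 2. If $f$ is algebraic and $\epsilon>0$, then $c$ is nonzero on a Weierstrass domain on which either $|f|\leq\epsilon$, or $|f-a|\leq r<|a|$ for some $a\in K$.}

Let $\rho$ be the infimum of the $r$ such that $c$ is nonzero on $Z(f\leq r)$.
If $\rho=0$ we are done.
If $\rho>0$ and $\rho\notin|K^\times|$, then $Z(f<\rho)$ is the intersection of the sets $Z(f\leq r)$ with $r>\rho$.
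So $c$ is nonzero on it, and Lemma \ref{FiberUC} contradicts the definition of $\rho$.

So $\rho\in|K^\times|$, and $c$ is nonzero on $Z(f\leq\rho)$ by overconvergence.
Apply Step 1 to this domain, after rescaling $f$.
We find that $c$ is nonzero on $Z(f-a\leq r)$ for some $a$ and some $r<\rho$.
By the definition of $\rho$, this forces $|a|>r$.

\medskip
\noindent\textit{Step 3.}
Choose a countable dense set of algebraic functions on $Z$.
Apply Step 2 successively to all pairs $(f,1/k)$ with $f$ in this set.
This gives a decreasing sequence of Weierstrass domains $Z_k$, on each of which $c$ is nonzero.
Let $Z_\infty$ be their intersection.
Then $c$ is nonzero in $H^i(Z_\infty,\cF)=\mathrm{colim}_k\,H^i(Z_k,\cF)$.

On $Z_\infty$, each function $f$ in our dense set either vanishes or satisfies $|f-a|\leq r<|a|$ for some constant $a$.
So $Z_\infty$ is a single point, and its completed residue field has the same value group and residue field as $K$.
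The absolute Galois group of such a field is pro-$p$.
Hence $H^i(Z_\infty,\cF)=0$ for $i>0$, a contradiction.
\end{proof}

\end{document}
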